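\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,thmtools,thm-restate,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\declaretheorem{theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\pw}{\mathsf{pw}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\dem}{\mathsf{dem}}

\title{The Optimal Loss of Directed Low Diameter Decompositions\\ in Digraphs of Bounded Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A directed low diameter decomposition (LDD) with loss $\beta$ deletes each edge $e$ with probability at most $\beta\cdot w(e)/\Delta$ and leaves only strongly connected components of weak diameter at most $\Delta$. An and Filtser recently achieved loss $O(\pw)$ for digraphs of pathwidth $\pw$. In undirected graphs the optimal loss is logarithmic in the pathwidth, and even in the treewidth. We show that neither fact carries over to digraphs.

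Our first result is that the optimal loss is $\Theta(\pw)$, for $n$-vertex digraphs in the whole range $\pw\le\log n$. Our second result is that for every fixed $k\ge4$, the optimal loss for treewidth $k$ is $\log n/\log^{(\Theta(k))}n$, where $\log^{(j)}$ is the $j$ times iterated logarithm. The upper bound is the first $o(\log n)$ bound for these digraphs, and it holds for the stronger notion of quasipartitions. For arbitrary $k$ we give an LDD with loss $O(\log n\log\log k)$.

Finally, the directed multicut and sparsest cut relaxations have integrality gap $\Omega(\log n/\log\log n)$ on planar acyclic digraphs of treewidth $3$. This refutes the directed analogue of the Gupta--Newman--Rabinovich--Sinclair conjecture.
\end{abstract}

\section{Introduction}
A low diameter decomposition breaks a graph at random into pieces of small diameter, while rarely cutting a short edge. For undirected graphs, the effect of structure on the quality of such decompositions is well understood. The optimal loss is $\Theta(\log n)$ in general~\cite{Bar96}. It drops to $\Theta(\log k)$ for graphs of pathwidth $k$~\cite{AGGNT19}, graphs of treewidth $k$~\cite{FFI25}, and $K_k$-minor-free graphs~\cite{CF25}.

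Two directed versions have been studied. The first is a main tool in near-linear time algorithms for negative-weight shortest paths. The second comes from directed cut problems. Below, the \emph{weak diameter} of a subgraph $C$ of $G$ is $\max_{u,v\in V(C)}d_G(u,v)$, and SCC stands for strongly connected component.

\begin{definition}[Directed LDD~\cite{BGW20,BNW25}]
Let $G=(V,E,w)$ be a digraph with nonnegative weights. A $(\beta,\Delta)$-LDD is a distribution over cutsets $S\subseteq E$ such that every SCC of $G\setminus S$ has weak diameter at most $\Delta$, and $\Pr[e\in S]\le\beta\cdot w(e)/\Delta$ for every $e\in E$. The number $\beta$ is the \emph{loss}.
\end{definition}

\begin{definition}[Quasipartition~\cite{MSS18}]
A $(\beta,\Delta)$-quasipartition is a $(\beta,\Delta)$-LDD in which $d_G(u,v)\le\Delta$ whenever $G\setminus S$ contains a $u$-$v$ path.
\end{definition}

Every digraph has an LDD with loss $O(\log n\log\log n)$~\cite{BFHL25}. Quasipartitions are known with loss $O(\tw\log n)$ for treewidth $\tw$~\cite{MSS18}, $O(1)$ for treewidth $2$ and $2^{O(\pw^2)}$ for pathwidth $\pw$~\cite{SSS19}, and $O(\log^2n)$ for planar digraphs~\cite{KS21}. The work closest to ours is by An and Filtser~\cite{AF26}. Their main theorem states that every digraph of pathwidth $k$ has an $(O(k),\Delta)$-LDD for every $\Delta>0$.

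The lower bound inherited from undirected graphs is only $\Omega(\log k)$. This leaves two natural ways to improve their theorem: lowering $O(k)$ towards $O(\log k)$, and replacing pathwidth by treewidth. We determine how far one can go in both directions.

The \emph{optimal loss} of a class of digraphs is the least $\beta$ such that every member has a $(\beta,\Delta)$-LDD for every $\Delta>0$. Logarithms are in base $2$, and we write $\log^{(0)}x=x$ and $\log^{(j+1)}x=\max\{1,\log(\log^{(j)}x)\}$. All hidden constants in the theorems are absolute. Our main result is that the true dependence on pathwidth is linear.

\begin{restatable}{theorem}{thmpw}\label{thm:pw}
Let $k\ge1$ and $n\ge2$. The optimal loss of digraphs with at most $n$ vertices and pathwidth at most $k$ is
\[
\Omega\big(\min\{k,\ \log n\}\big)\qquad\text{and}\qquad O\big(\min\{k,\ \log n\cdot\log^{(2)}k\}\big).
\]
In particular, it is $\Theta(k)$ whenever $k\le\log n$.
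\end{restatable}

The term $O(k)$ is the theorem of~\cite{AF26}; we prove the other bounds. For treewidth, no bound independent of $n$ exists.

\begin{restatable}{theorem}{thmlb}\label{thm:lb}
Let $k\ge4$ and $n\ge4$. The optimal loss of digraphs with at most $n$ vertices and treewidth at most $k$ is $\Omega(\log n/\log^{(\lfloor k/2\rfloor)}n)$.
\end{restatable}

Thus $K_6$-minor-free digraphs can require loss $\Omega(\log n/\log\log n)$, and treewidth $O(\log^*n)$ already forces loss $\Omega(\log n)$. The next theorem shows that the iterated logarithm is the correct behavior.

\begin{restatable}{theorem}{thmub}\label{thm:ub}
Let $G$ be an $n$-vertex digraph of treewidth at most $k$, where $k\ge1$, and let $\Delta>0$. Then $G$ has
\begin{enumerate}
\item[(a)] a $(\beta,\Delta)$-quasipartition with $\beta=O(k^3\log n/\log^{(3k+5)}n)$, and
\item[(b)] a $(\beta,\Delta)$-LDD with $\beta=O(\log n\cdot\log^{(2)}k)$.
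\end{enumerate}
\end{restatable}

Hence, for each fixed $k\ge4$, the best loss for both notions is $\log n/\log^{(\Theta(k))}n$. Table~\ref{tab:ldd} compares these bounds with earlier ones.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Graph family}&\textbf{Partition type}&\textbf{Loss}&\textbf{Reference}\\\hline
Pathwidth or treewidth $k$&Undirected LDD&$\Theta(\log k)$&\cite{AGGNT19,FFI25}\\\hline
General&Directed LDD&$O(\log n\log\log n)$&\cite{BFHL25}\\\hline
Pathwidth $k$&Directed LDD&$O(k)$&\cite{AF26}\\\hline
Treewidth $k$&Quasipartition&$O(k\log n)$&\cite{MSS18}\\\hline\hline
Pathwidth $k\le\log n$&Directed LDD&$\Theta(k)$&Theorem~\ref{thm:pw}\\\hline
Fixed treewidth $k\ge4$&Both directed notions&$\log n/\log^{(\Theta(k))}n$&Theorems~\ref{thm:lb}, \ref{thm:ub}\\\hline
Treewidth $k$&Directed LDD&$O(\log n\log\log k)$&Theorem~\ref{thm:ub}\\\hline
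Planar, treewidth $3$&Quasipartition&$\Omega(\log n/\log\log n)$&Theorem~\ref{thm:gap}\\\hline
\end{tabular}
\caption{Earlier bounds (top) and new bounds (bottom).}\label{tab:ldd}
\end{table}

Our construction also applies to flow-cut gaps. Salmasi, Sidiropoulos, and Sridhar~\cite{SSS19} asked whether the directed flow-cut gap is bounded on every minor-free family. This is the directed analogue of the conjecture of Gupta, Newman, Rabinovich, and Sinclair~\cite{GNRS04}, whose planar and bounded-treewidth cases were recently announced~\cite{OAI26}. A related open problem, recalled in~\cite{LTY26}, is whether planar digraphs have quasipartitions of constant loss, in analogy with~\cite{KPR93}. Both answers are negative.

\begin{restatable}{theorem}{thmgap}\label{thm:gap}
For every sufficiently large $n$ there is a planar acyclic digraph with at most $n$ vertices and treewidth at most $3$ on which the LP relaxations of Directed Non-Bipartite Sparsest Cut and Directed Multicut have integrality gap $\Omega(\log n/\log\log n)$. For suitable weights and $\Delta$, its quasipartitions have loss $\Omega(\log n/\log\log n)$.
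\end{restatable}

So the $O(\tw\log n)$ bound of~\cite{AF26} on the sparsest cut gap is tight up to a factor $O(\log\log n)$ for every fixed $\tw\ge3$. Together with~\cite{SSS19}, the theorem also shows that treewidth $k$ guarantees quasipartitions of constant loss exactly when $k\le2$.

\paragraph{What remains open.}
We do not determine the exact number of iterated logarithms, which lies between $\lfloor k/2\rfloor$ and $3k+5$. We also do not remove the factor $\log\log k$; for $k=n$ this is the open problem for general digraphs. Whether planar digraphs, or digraphs of treewidth $3$, have LDDs of constant loss is not settled here.

\section{Preliminaries}
\paragraph{Graph notations.}
Digraphs are finite and have no loops. Paths and cycles are directed, and their length is their total weight. The out-ball $B^+(z,r)$ is the set $\{x: d_G(z,x)\le r\}$, and the in-ball $B^-(z,r)$ is $\{x:d_G(x,z)\le r\}$. Balls always refer to distances in the input digraph $G$. We write $\delta^+(B)$ for the set of edges leaving $B$.

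\paragraph{Treewidth and pathwidth.}
A tree decomposition assigns a bag of vertices to each node of a tree. Both endpoints of each edge must share a bag, and the bags containing any given vertex must form a nonempty subtree. Its width is the largest bag size minus one. The treewidth $\tw(G)$ is the smallest possible width, and the pathwidth $\pw(G)$ is the smallest width when the tree is a path. Edge directions play no role. We abbreviate $\pi(G)=\pw(G)+1$.

\begin{lemma}[Bodlaender~\cite{Bod88}]\label{lem:bod}
An $n$-vertex graph of treewidth at most $k$ has a rooted binary tree decomposition of depth $O(\log n)$ and width at most $3k+2$.
\end{lemma}

\paragraph{Capacities and volumes.}
Given capacities $c:E\to\mathbb R_{\ge0}$ and a set or subgraph $F$ of edges, let $c(F)=\sum_{e\in F}c(e)$ and $\vol(F)=\sum_{e\in F}c(e)w(e)$. The following two facts are standard; for the first, see~\cite{CV02,BFHL25}.

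\begin{lemma}\label{lem:dual}
Let $\mathcal S$ be a family of cutsets. Suppose that for all capacities $c$, some $S\in\mathcal S$ has $c(S)\le\beta\cdot\vol(G)/\Delta$. Then there is a distribution over $\mathcal S$ with $\Pr[e\in S]\le\beta\cdot w(e)/\Delta$ for every edge $e$.
\end{lemma}
\begin{proof}
Consider the finite zero-sum game in which the minimizer picks $S$, the maximizer picks $e$, and the payoff is $\mathbf 1[e\in S]-\beta w(e)/\Delta$. Every mixed strategy $c$ of the maximizer has a response of payoff at most $0$. The minimax theorem gives the distribution.
\end{proof}

\begin{lemma}\label{lem:avg}
Let $z\in V$, let $F\subseteq E$, and let $J\subseteq[0,1]$ have Lebesgue measure $|J|>0$. Some $r\in J$ satisfies $c(F\cap\delta^+(B^+(z,r)))\le\vol(F)/|J|$.
\end{lemma}
\begin{proof}
An edge $e=(x,y)$ leaves the ball exactly when $d_G(z,x)\le r<d_G(z,y)$. These radii have measure at most $w(e)$. Now average over $J$.
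\end{proof}

\section{Technical Overview}
\paragraph{Why the undirected argument stops.}
In an undirected graph, an edge that lies inside a carved ball is never threatened again. This is why $k$ threats cost only $O(\log k)$. An and Filtser~\cite{AF26} point out that their algorithm lacks this feature, and so pays for each of its $k$ rounds. We build digraphs in which every algorithm must do so.

\paragraph{The lower bound.}
Take $m$ copies of a network with a source and a sink, and join them in a ring, each sink to the next source. Add a new source with an edge to every old source, and a new sink with an edge from every old sink. All added edges have weight $0$, so they cannot be cut. Repeat this $p$ times, starting from a single edge of weight $1$.

Every cycle has length at least $m$, so an LDD with $\Delta=m/3$ must destroy all cycles. To break a ring it must block one of the $m$ copies, and to block a copy it must cut \emph{all} unit edges in it. The other $m-1$ copies still contain rings of their own. Hence at most a $(1-1/m)^p$ fraction of the unit edges survives, and the loss is $\Omega(p)$ once $m\ge p$. The pathwidth is $O(p)$ and the treewidth is at most $4$.

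The count $(1-1/m)^p$ is the folklore count for acyclic sets in a lexicographic power of a directed cycle. A similar product structure underlies the multicut example of~\cite{SSZ04}, and recursive edge replacement is a standard source of lower bounds~\cite{GNRS04,GTW13}. The point here is that one source and one sink per level realize the product within constant treewidth. We then replace the ring by a subdivision of an instance that is already hard. Each such round adds $2$ to the treewidth and one iteration to the logarithm.

\paragraph{The upper bound.}
M\'emoli, Sidiropoulos, and Sridhar~\cite{MSS18} cut a ball around each separator vertex at each of $O(\log n)$ levels, and every edge pays at every level. We let most edges skip most levels. An edge has only $O(k)$ distances from the current bag, so among $O(k)$ widely separated scales, one contains none of them. After we cut small balls at that scale, only bag vertices extremely close to the edge can still reach it. For many subsequent levels, we can then choose radii whose boundaries miss all such tiny neighborhoods. The small balls are expensive, but their cost is spread over the skipped levels. This requires each scale to be exponentially smaller than the previous one, which produces a tower of height $O(k)$.

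\section{Lower Bounds for Bounded-Pathwidth and Bounded-Treewidth Digraphs}
\thmpw*
\thmlb*
In this section we prove the two lower bounds. The upper bound in Theorem~\ref{thm:pw} follows from~\cite{AF26} and Theorem~\ref{thm:ub}(b), as $\tw(G)\le\pw(G)$.

A \emph{$0/1$-digraph} has weights in $\{0,1\}$, and its edges of weight $1$, the \emph{unit edges}, are pairwise vertex-disjoint. It is \emph{clean} if every unit edge is the only edge leaving its tail.

\begin{definition}
A \emph{gadget} is a $0/1$-digraph $H$ that has a cycle but no cycle of length $0$. Let $g(H)$ be the length of its shortest cycle. Let $\rho(H)$ be the smallest fraction of its unit edges whose deletion makes it acyclic. The \emph{hardness} of $H$ is $\gamma(H)=g(H)\rho(H)$.
\end{definition}

\begin{lemma}\label{lem:hard}
If a gadget $H$ has a $(\beta,\Delta)$-LDD for $\Delta=g(H)/3$, then $\beta\ge\gamma(H)/3$.
\end{lemma}
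\begin{proof}
Edges of weight $0$ are never cut. Distinct vertices $u,v$ of an SCC satisfy $d_H(u,v)+d_H(v,u)\ge g(H)>2\Delta$, so $H\setminus S$ must be acyclic. If $H$ has $N$ unit edges, then $\rho(H)N\le\mathbb E|S|\le\beta N/\Delta$.
\end{proof}

Our main tool is the following lemma, which we prove in Section~\ref{sec:amp}.

\begin{restatable}{lemma}{lemamp}\label{lem:amp}
For every gadget $H$ and integer $p\ge1$ there is a gadget $H^*$ with
\begin{align*}
\gamma(H^*)&\ge(p-\tfrac12)\,\gamma(H), & |V(H^*)|&\le(4p^2|V(H)|)^p,\\
\tw(H^*)&\le\max\{\tw(H),2\}+2, & \pi(H^*)&\le p\,(\pi(H)+2)+2.
\end{align*}
\end{restatable}

Let $C_2$ be the cycle made of one unit edge and one edge of weight $0$. It has $\gamma(C_2)=1$ and $\pi(C_2)=2$. One application of Lemma~\ref{lem:amp} to $C_2$ already gives hardness $p-\frac12$ with pathwidth at most $4p+1$ and treewidth at most $4$. Repeated applications reach the same hardness with fewer vertices.

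\begin{lemma}\label{lem:iter}
For every integer $j\ge1$ and real $L\ge2$ there is a gadget $H$ with
\[
|V(H)|\le2^L,\qquad\tw(H)\le2j+2,\qquad\pi(H)\le2L,\qquad\gamma(H)\ge\frac{L}{256\log^{(j)}L}.
\]
\end{lemma}
\begin{proof}
Let $\lambda_0=\log L$ and $\lambda_{i+1}=2\log\lambda_i$, and stop at the first index $m$ with $m=j-1$ or $\lambda_m<16$. Put $L_i=2^{\lambda_i}$, so that $L_0=L$ and $L_{i+1}=\lambda_i^2$. For $i<m$ we have $\lambda_i\ge16$ and $8\le\lambda_{i+1}\le\lambda_i/2$. Therefore $\lambda_m\ge1$ and
\begin{equation}\label{eq:sum}
\sum_{i<m}1/\lambda_i\le1/8.
\end{equation}
For $y\ge1$ we have $2\log(8y)\le8\max\{1,\log y\}$, so by induction $\lambda_i\le8\log^{(i+1)}L$. Under either stopping condition, then, $\lambda_m\le16\log^{(j)}L$. We construct gadgets $H_m,\dots,H_0$ with $|V(H_i)|\le2^{L_i}$.

To obtain $H_m$, let $x=L_m/(2\lambda_m+3)$ and $p=\lfloor x\rfloor$. If $p\le1$, take $H_m=C_2$. Otherwise apply Lemma~\ref{lem:amp} to $C_2$ and $p$. The result has at most $(8p^2)^p\le2^{p(2\lambda_m+3)}\le2^{L_m}$ vertices, and $\pi(H_m)\le4p+2\le5p$. In both cases,
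\[
\tw(H_m)\le4,\qquad\pi(H_m)\le L_m,\qquad\gamma(H_m)\ge x/2\ge L_m/(10\lambda_m).
\]

For $i<m$, write $\lambda=\lambda_i$ and obtain $H_i$ by applying Lemma~\ref{lem:amp} to $H_{i+1}$ and $p=\lfloor L_i/(\lambda^2+2\lambda+2)\rfloor\ge1$. It has at most $(4p^22^{\lambda^2})^p\le2^{p(\lambda^2+2\lambda+2)}\le2^{L_i}$ vertices. Since $\lambda\ge16$,
\[
(p-\tfrac12)\frac{L_{i+1}}{L_i}\ge\frac{\lambda^2}{\lambda^2+2\lambda+2}-\frac{3\lambda^2}{2\cdot2^\lambda}\ge1-\frac3\lambda.
\]
Using also $p/L_i\le1/\lambda^2$ and $L_i\ge\lambda^2$, we get
\[
\frac{\gamma(H_i)}{L_i}\ge\Big(1-\frac3{\lambda_i}\Big)\frac{\gamma(H_{i+1})}{L_{i+1}},\qquad
\frac{\pi(H_i)}{L_i}\le\frac{\pi(H_{i+1})}{L_{i+1}}+\frac4{\lambda_i^2}.
\]
By~\eqref{eq:sum}, $\gamma(H_0)\ge\frac58\cdot L/(10\lambda_m)=L/(16\lambda_m)$ and $\pi(H_0)\le2L$. Finally, $\tw(H_0)\le4+2m\le2j+2$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:pw} and~\ref{thm:lb}]
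For Theorem~\ref{thm:lb}, apply Lemmas~\ref{lem:hard} and~\ref{lem:iter} with $L=\log n$ and $j=\lfloor k/2\rfloor-1$. For Theorem~\ref{thm:pw}, let $L=\min\{k/2,\log n\}$. If $L<2$, the gadget $C_2$ suffices. Otherwise apply the two lemmas with $j$ so large that $\log^{(j)}L=1$.
\end{proof}

\subsection{Amplifying hardness}\label{sec:amp}
\paragraph{Construction.}
Let $H$ be a clean $0/1$-digraph with $N\ge1$ unit edges. We define $0/1$-digraphs $T_p=T_p(H)$, each with two terminals: a \emph{source} $s$ and a \emph{sink} $t$. The digraph $T_0$ is a single unit edge $(s,t)$. To build $T_p$, start from $H$ and two new vertices $s,t$, and do the following for every unit edge $(x,y)$ of $H$:
\begin{itemize}
\item replace $(x,y)$ by a fresh copy of $T_{p-1}$ with source $x$ and sink $y$, called a \emph{child} of $T_p$;
\item add the edges $(s,x)$ and $(y,t)$ with weight $0$.
\end{itemize}
Then $T_p$ has $N^p$ unit edges. No edge enters its source, and no edge leaves its sink.

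\begin{lemma}\label{lem:basic}
For every $p\ge1$:
\begin{enumerate}
\item[(a)] Every $s$-$t$ path in $T_p$ has length at least $1$. Every unit edge lies on an $s$-$t$ path that has no other unit edge.
\item[(b)] For every cycle of $T_p$ there is a cycle of $H$ that is no longer.
\item[(c)] $|V(T_p)|\le(2|V(H)|)^p$, $\ \tw(T_p)\le\tw(H)+2$, and $\pi(T_p)\le p\,\pi(H)+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $p$. Note that (a) and (b) hold for $T_0$.

(a) A path from $s$ first moves to the source $x$ of a child. As $H$ is clean, all edges leaving $x$ belong to this child. So the path crosses the child from source to sink, which takes length at least $1$. For the second claim, take the path given by induction in the child containing the edge, and extend it by $(s,x)$ and $(y,t)$.

(b) A cycle avoids $s$ and $t$. If it lies within a child, induction applies. Otherwise it consists of weight-$0$ edges of $H$ and of source-to-sink paths in children. Replace each such path by the corresponding unit edge of $H$. By (a), this does not increase the length.

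(c) Let $v_p=|V(T_p)|\ge2$ and $v=|V(H)|\ge2N$. Then $v_1=v+2\le2v$ and $v_p\le v+2+Nv_{p-1}\le2v\cdot v_{p-1}$.

For the treewidth, we build a decomposition in which some bag contains both terminals. Add $s,t$ to every bag of an optimal tree decomposition of $H$. For each unit edge $(x,y)$ of $H$, join a bag containing $x,y$ to a bag of the child's decomposition that contains $x,y$. The width stays at most $\tw(H)+2$.

For the pathwidth, we show that $T_p\setminus\{s,t\}$ has a path decomposition with bags of size at most $p\,\pi(H)$. Start with an optimal path decomposition of $H$. For each unit edge $(x,y)$, choose an original bag $X\supseteq\{x,y\}$. Let $Y_1,Y_2,\dots$ be the bags given by induction for the child without its terminals (there are none if $p=1$). Insert $X\cup Y_1,X\cup Y_2,\dots$ directly after $X$. This gives the required decomposition, and it remains to add $s,t$ to all bags.
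\end{proof}

\begin{lemma}\label{lem:rho}
If $H$ is a clean gadget and $p\ge1$, then $T_p$ is a gadget with $g(T_p)\ge g(H)$ and $1-\rho(T_p)\le(1-\rho(H))^p$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}(a), every cycle of $H$ gives a cycle of $T_p$, and by (b) we have $g(T_p)\ge g(H)$. Write $\rho=\rho(H)$. We prove by induction that if deleting a set $S$ of unit edges makes $T_p$ acyclic, then at most $((1-\rho)N)^p$ unit edges remain. For $p=0$ this is trivial.

Call a child \emph{dead} if all of its unit edges are in $S$. By Lemma~\ref{lem:basic}(a), any other child still has a path from its source to its sink. So the unit edges of $H$ with dead children meet every cycle of $H$, and at most $(1-\rho)N$ children are not dead. Each of these is acyclic after the deletion, and thus keeps at most $((1-\rho)N)^{p-1}$ unit edges.
\end{proof}

\lemamp*
\begin{proof}
Let $q=p^2$. Form $H'$ by replacing each unit edge $(u,v)$ of $H$ with a path $u,x_1,y_1,\dots,x_q,y_q,v$ through new vertices. The edges $(x_i,y_i)$ get weight $1$ and the others get weight $0$. Then $H'$ is a clean gadget with
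\[
g(H')=q\,g(H),\qquad\rho(H')=\rho(H)/q,\qquad|V(H')|\le2q|V(H)|.
\]
Subdividing edges gives $\tw(H')\le\max\{\tw(H),2\}$. Also $\pi(H')\le\pi(H)+2$, since we can repeat a bag containing $u,v$ and add two consecutive new vertices to each repetition.

Let $H^*=T_p(H')$. Lemma~\ref{lem:basic}(c) gives the bounds on its size and widths. With $g=g(H)$ and $\rho=\rho(H)\le1$, Lemma~\ref{lem:rho} gives
\[
\gamma(H^*)\ge qg\Big(1-\Big(1-\frac\rho q\Big)^p\Big)\ge qg\Big(\frac{p\rho}q-\frac{p^2\rho^2}{2q^2}\Big)=g\rho\Big(p-\frac\rho2\Big)\ge(p-\tfrac12)\gamma(H).\qedhere
\]
\end{proof}

\paragraph{Remark.}
Zero weights are only a convenience. Raise them to some $\varepsilon>0$, and keep $\Delta=g(H)/3$. If $\varepsilon$ is small enough, an LDD with loss $\beta\le\gamma(H)$ cuts none of these edges with probability at least $1/2$. The proof of Lemma~\ref{lem:hard} then gives $\beta\ge\gamma(H)/6$.

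\section{Decompositions for Bounded-Treewidth Digraphs}
\thmub*
By Lemma~\ref{lem:dual}, it suffices to fix arbitrary capacities $c$ and find one valid cutset of capacity at most $\beta\cdot\vol(G)/\Delta$. Scaling the weights lets us choose the value of $\Delta$. We prove (a) in Sections~\ref{sec:alg} and~\ref{sec:ana}, and (b) in Section~\ref{sec:sey}.

\subsection{Shielded carving}\label{sec:alg}
Set $\Delta=2$ and $b=3k+3$. Take the decomposition of Lemma~\ref{lem:bod}, whose bags $X_\nu$ have size at most $b$. Let $h=O(\log n)$ be an upper bound on its number of levels, with $h\ge\log n$. Assign each edge to one node whose bag contains both of its endpoints. Let $E_\nu$ be the set of edges assigned to the subtree rooted at $\nu$. Then $\sum_\nu\vol(E_\nu)\le h\cdot\vol(G)$, and the decomposition has the following property.
\begin{itemize}
\item[$(*)$] If an endpoint of an edge of $E_\nu$ appears in a bag outside the subtree of $\nu$, then it lies in $X_\nu$.
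\end{itemize}

\paragraph{Parameters.}
Let $Y=\log^{(b+1)}n$ and $a=\lfloor\sqrt Y/2\rfloor$. We aim for loss $O(k^3\log n/\sqrt Y)$, which suffices since $\log^{(3k+5)}n=\max\{1,\log Y\}\le2\sqrt Y$. If $a<2b(b+1)$, then $\sqrt Y=O(k^2)$, and the $(O(k\log n),\Delta)$-quasipartition of~\cite{MSS18} already achieves this. So assume $a\ge2b(b+1)$. Define scales $\varepsilon_j$ and integer durations $\tau_j$ by
\[
\varepsilon_1=1,\qquad\tau_j=\frac{a^2}{\varepsilon_j},\qquad\varepsilon_{j+1}=\frac1{a\,2^{\tau_j}}\qquad(1\le j\le b+1).
\]
We have $4\tau_1\le Y$ and $4\tau_{j+1}=4a^32^{\tau_j}\le2^{4\tau_j}$. Since $Y>1$, induction gives $4\tau_j\le\log^{(b+2-j)}n$. In particular,
\begin{equation}\label{eq:tau}
\tau_j\le h\qquad\text{for all }1\le j\le b+1.
\end{equation}

An edge $(x,y)\in E_\nu$ is \emph{$j$-clear at $\nu$} if no $z\in X_\nu$ has $d_G(z,y)\in(\varepsilon_{j+1},\varepsilon_j]$. These $b+1$ intervals are disjoint and $|X_\nu|\le b$. Hence every edge of $E_\nu$ is $j$-clear at $\nu$ for some $j$.

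\paragraph{Algorithm.}
Algorithm~\ref{alg} hands out \emph{shields} to edges. A shield is a pair $(\mu,j)$. It is \emph{active} at a node $\nu$ if $\mu$ lies in the subtree of $\nu$, fewer than $\tau_j$ levels below $\nu$; this includes $\mu=\nu$. For $z\in X_\nu$, the set of \emph{forbidden radii} is
\[
Z(\nu,z)=\bigcup_{(\mu,j)\text{ active at }\nu}\ \ \bigcup_{z'\in X_\mu}\big[\,d_G(z,z'),\ d_G(z,z')+\varepsilon_{j+1}\big),
\]
where infinite distances contribute nothing. For each $j$, fewer than $2^{\tau_j}$ nodes $\mu$ take part. Therefore
\begin{equation}\label{eq:forb}
|Z(\nu,z)|\le\sum_{j=1}^{b+1}2^{\tau_j}\,b\,\varepsilon_{j+1}=\frac{b(b+1)}a\le\frac12.
\end{equation}
We write $\textsf{Cut}(z,F,J)$ for the set $F\cap\delta^+(B^+(z,r))$, where $r\in J$ is given by Lemma~\ref{lem:avg}.

\begin{algorithm}[h]
\caption{\textsf{Shielded-Carving}$(G,c)$}\label{alg}
\begin{algorithmic}[1]
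\State $S\gets\emptyset$
\ForAll{nodes $\nu$, children before parents}
  \State $U\gets$ the edges of $E_\nu$ that hold no shield active at $\nu$
  \For{$j=1,\dots,b+1$}
    \State $U_j\gets$ the edges of $U$ that are $j$-clear at $\nu$
    \If{$\vol(U_j)>\vol(E_\nu)/a$}
      \State add $\textsf{Cut}(z,E_\nu,[0,\varepsilon_j])$ to $S$ for every $z\in X_\nu$\label{line:small}
      \State give the shield $(\nu,j)$ to every edge of $U_j$, and set $U\gets U\setminus U_j$
    \EndIf
  \EndFor
  \State add $\textsf{Cut}(z,U,[0,1]\setminus Z(\nu,z))$ to $S$ for every $z\in X_\nu$\label{line:large}
\EndFor
\State\Return $S$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}\label{sec:ana}
We first show that sparing the shielded edges in line~\ref{line:large} does no harm.

\begin{lemma}\label{lem:correct}
Let $z\in X_\nu$, and let $Q$ be a path that starts at $z$ and uses only edges of $E_\nu\setminus S$. Then every vertex of $Q$ lies in $B^+(z,1)$.
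\end{lemma}
\begin{proof}
Let $r\le1$ be the radius chosen for $\nu$ and $z$ in line~\ref{line:large}. Suppose that $Q$ leaves $B^+(z,r)$, and truncate it after the first edge $e=(x,y)$ that does so. Since $e\notin S$, it was not in $U$. So it holds a shield $(\mu,j)$ that is active at $\nu$, and $e\in E_\mu$.

Consider the longest suffix of $Q$ whose edges all lie in $E_\mu$, and let $z'$ be its first vertex. Either $z'=z\in X_\nu$, or $z'$ is also an endpoint of an edge outside $E_\mu$. In both cases $z'\in X_\mu$, trivially or by $(*)$. As $z'$ precedes $y$ on $Q$, we have $d_G(z,z')\le r$.

When the shield was given, line~\ref{line:small} cut every edge of $E_\mu$ leaving some out-ball around $z'$ of radius at most $\varepsilon_j$. The suffix avoids $S$, so $d_G(z',y)\le\varepsilon_j$. Since $e$ is $j$-clear at $\mu$, in fact $d_G(z',y)\le\varepsilon_{j+1}$. Thus
\[
d_G(z,z')\le r<d_G(z,y)\le d_G(z,z')+\varepsilon_{j+1}.
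\]
This means $r\in Z(\nu,z)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cost}
$c(S)\le 4b(b+1)\cdot\frac ha\cdot\vol(G)$.
\end{lemma}
\begin{proof}
When line~\ref{line:large} is reached, for each $j$ the $j$-clear edges of $U$ have volume at most $\vol(E_\nu)/a$. So $\vol(U)\le(b+1)\vol(E_\nu)/a$. By Lemma~\ref{lem:avg} and~\eqref{eq:forb}, this line adds capacity at most $2b\cdot\vol(U)$. Summed over all nodes, this is at most $2b(b+1)\frac ha\vol(G)$.

One execution of line~\ref{line:small} adds capacity at most $b\cdot\vol(E_\nu)/\varepsilon_j\le ab\cdot\vol(U_j)/\varepsilon_j$. We charge it to the edges of $U_j$, at rate $ab/\varepsilon_j$ per unit of volume. An edge that receives $(\nu,j)$ is next charged at least $\tau_j$ levels higher. By~\eqref{eq:tau}, it is charged at most $\lceil h/\tau_j\rceil\le2h/\tau_j$ times for index $j$. Its total rate for this index is at most $2hab/(\tau_j\varepsilon_j)=2bh/a$. Summing over the $b+1$ indices gives another $2b(b+1)\frac ha\vol(G)$.
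\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}(a)]
Run the algorithm on $G$ and on its reverse, with the same sets $E_\nu$, and let $S$ be the union of the two cutsets. Let $Q$ be a $u$-$v$ path in $G\setminus S$ with at least one edge. Let $\nu$ be the lowest node such that $E_\nu$ contains all edges of $Q$. Either some edge of $Q$ is assigned to $\nu$, or two consecutive edges belong to the subtrees of different children. In both cases $Q$ contains a vertex $z\in X_\nu$, in the second case by $(*)$.

Lemma~\ref{lem:correct} gives $d_G(z,v)\le1$, and applied to the reverse digraph it gives $d_G(u,z)\le1$. Hence $d_G(u,v)\le\Delta$. By Lemmas~\ref{lem:dual} and~\ref{lem:cost}, the loss is $O(b^2h/a)=O(k^2\log n/\sqrt Y)$.
\end{proof}

\subsection{Large treewidth}\label{sec:sey}
For part (b) we combine separators with Seymour's region growing~\cite{Sey95}, in the form for terminals due to Even, Naor, Schieber, and Sudan~\cite{ENSS98}. The next lemma adapts their argument to weak diameter.

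\begin{lemma}\label{lem:term}
Let $H$ be a subgraph of $G$, and let $W\subseteq V(H)$ have size at most $K$, where $K\ge4$. There is a cutset $S\subseteq E(H)$ with $c(S)=O(\log K\log\log K)\cdot\vol(H)/\Delta$ such that every SCC of $H\setminus S$ that meets $W$ has weak diameter at most $\Delta$.
\end{lemma}
\begin{proof}
Set $\Delta=4$. For each $z\in W$ we make two cuts, each inside the current SCC of $z$. The first removes the edges leaving an out-ball around $z$, and the second removes the edges entering an in-ball around $z$. Both radii are at most $2$, so the final SCC of $z$ has weak diameter at most $4$. If $\vol(H)=0$, all these cuts have capacity $0$. Otherwise let $\sigma=\vol(H)/K$ and $\Lambda=\ln\ln(3(K+1))$. We describe the choice of radius for an out-ball; in-balls are symmetric.

Let $C$ be the current SCC of $z$, let $M=\vol(C)$, and let $f=d_G(z,\cdot)$. For each edge $e=(x,y)$ of $C$, spread mass $c(e)w(e)$ uniformly over $[f(x),f(y)]$ if $f(x)<f(y)$, and put it at the point $f(x)$ otherwise. Let $A(r)$ be the mass in $[0,r]$. If $r$ is not a value of $f$, the cut at radius $r$ has capacity at most $A'(r)$. The edges of $C$ with both ends inside the ball have volume at most $A(r)$. Those with both ends outside have volume at most $M-A(r)$.

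If $A(1)\le M/2$, let $I=(0,1)$ and $m(r)=A(r)$. Otherwise let $I=(1,2)$ and $m(r)=M-A(r)$. On $I$, the function $m$ is monotone and at most $M/2$. Put $R(r)=(M+\sigma)/(m(r)+\sigma)\in[1,K+1]$. The function $\ln\ln(3R(r))$ is monotone with values in $[0,\Lambda]$. So at some $r\in I$ that is not a value of $f$, its derivative has absolute value at most $\Lambda$. We cut at this radius. Writing $m=m(r)$ and $R=R(r)$, the capacity of the cut is at most
\[
A'(r)\le\Lambda\,(m+\sigma)\ln(3R).
\]

There are at most $2K$ cuts, so those with $m<\sigma$ cost at most $4\Lambda\ln(3(K+1))\vol(H)$ together. If $m\ge\sigma$, then $R\ge3/2$, so $\ln(3R)\le4\ln R$ and the cut costs at most $8\Lambda\,m\ln R$. To sum these costs, let $\Phi(x)=x\ln(1+x/\sigma)$, which is increasing and superadditive. Consider the sum of $\Phi(\vol(C))$ over all current SCCs. Each cut lowers it by at least
\[
\Phi(M)-\Phi(m)-\Phi(M-m)\ge m\ln R.
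\]
The sum is nonnegative and starts at no more than $\vol(H)\ln(K+1)$. Hence the cuts with $m\ge\sigma$ cost at most $8\Lambda\ln(K+1)\vol(H)$ together.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}(b)]
We may assume $k<n$. Every induced subgraph $H$ on $N$ vertices has a set $W$ of at most $(k+1)^2$ vertices such that each weakly connected component of $H\setminus W$ has at most $N/(k+1)$ vertices. To find it, root a tree decomposition of $H$ of width at most $k$. Repeatedly pick a lowest node whose subtree contains more than $N/(k+1)$ unmarked vertices, add its bag to $W$, and mark these vertices. This happens at most $k$ times.

Starting from $H=G$, apply Lemma~\ref{lem:term} to $H$ and $W$ with $K=(k+1)^2$, and recurse on the weakly connected components of $H\setminus W$. Let $S$ be the union of all cutsets. Given an SCC of $G\setminus S$, consider the deepest subgraph $H$ of the recursion that contains it. The SCC must meet the set $W$ of $H$, so its weak diameter is at most $\Delta$.

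The recursion has $O(\log n/\log(k+1))$ levels, and the subgraphs on each level are disjoint. Therefore $c(S)=O(\log n\cdot\log^{(2)}k)\cdot\vol(G)/\Delta$, and Lemma~\ref{lem:dual} completes the proof.
\end{proof}

\section{Directed Sparsest Cut Problem for Planar Digraphs of Treewidth Three}
\paragraph{The problems.}
We are given capacities $c$ and terminal pairs $(s_i,t_i)$ with demands $\dem(i)$. A cutset $S$ \emph{separates} a pair if $G\setminus S$ has no $s_i$-$t_i$ path, and $\dem(S)$ is the total demand that it separates. Directed Non-Bipartite Sparsest Cut asks to minimize $c(S)/\dem(S)$. Its LP relaxation minimizes $\sum_ec(e)\ell(e)$ over lengths $\ell\ge0$ with $\sum_i\dem(i)\,d_\ell(s_i,t_i)\ge1$. Directed Multicut asks for a cheapest cutset separating all pairs. Its relaxation has the same objective and requires $d_\ell(s_i,t_i)\ge1$ for every $i$.

\thmgap*
\begin{proof}
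Let $p$ be the largest integer with $(4p)^p\le n$, so $p=\Theta(\log n/\log\log n)$. Let $P$ be the path $x_1,y_1,\dots,x_p,y_p$, in which the edges $(x_j,y_j)$ have weight $1$ and the others have weight $0$. It is a clean $0/1$-digraph. Let $G=T_p(P)$. By Lemma~\ref{lem:basic}, $G$ is acyclic and has at most $n$ vertices and treewidth at most $3$.

We claim that $T_i(P)$ stays planar when an edge $st$ is added. A path together with two adjacent vertices joined to all of its vertices is planar. By induction, replacing an edge $(x_j,y_j)$ by a child amounts to gluing two planar graphs along an edge, which preserves planarity. So $G$ is planar.

\medskip\noindent\emph{The instance.}
For $0\le i\le p$, the construction of $G$ contains $p^{p-i}$ copies of $T_i(P)$, which we call \emph{blocks of level $i$}. Each has $p^i$ unit edges. For every block of level $i\ge1$, let the ends $(x_1,y_p)$ of its top copy of $P$ be a terminal pair with demand $p^{i-1}$. The total demand is $p^p$. Give capacity $1$ to the unit edges and capacity $p^p$ to all others.

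The source of a block has an edge to $x_1$, and $y_p$ has an edge to its sink. As $G$ is acyclic, an $x_1$-$y_p$ path avoids both terminals of the block. It therefore stays in the block and crosses its $p$ children in order. So every terminal pair is at distance at least $p$.

\medskip\noindent\emph{Integral solutions.}
We show that every cutset satisfies
\begin{equation}\label{eq:dem}
\dem(S)\le2\,c(S).
\end{equation}
This is clear if $S$ contains an edge of weight $0$, so assume it does not. Call a block \emph{dead} if all of its unit edges are in $S$. By Lemma~\ref{lem:basic}(a), a block whose pair is separated has a dead child. There are two kinds of such blocks.
\begin{itemize}
\item The block is itself dead. Its demand is $1/p$ times its number of unit edges. Each edge of $S$ lies in $p$ blocks of positive level, so these demands sum to at most $|S|$.
\item The block is not dead. Then its dead child is a maximal dead block, and its demand equals the number of unit edges of this child. Maximal dead blocks share no edges, so these demands also sum to at most $|S|$.
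\end{itemize}
This proves~\eqref{eq:dem}. So every cut has sparsity at least $1/2$, and every multicut has capacity at least $p^p/2$.

\medskip\noindent\emph{Fractional solutions.}
We have $\vol(G)=p^p$ and $\sum_i\dem(i)\,d_G(s_i,t_i)\ge p^{p+1}$. Hence $\ell=w/p^{p+1}$ is feasible for the sparsest cut relaxation, with value $1/p$. Likewise $\ell=w/p$ is feasible for the multicut relaxation, with value $p^{p-1}$. Both gaps are at least $p/2$.

Finally, consider a $(\beta,p/2)$-quasipartition of $G$. Every cutset in its support is a multicut made of unit edges. Thus $p^p/2\le\mathbb E|S|\le2\beta p^{p-1}$, which gives $\beta\ge p/4$.
\end{proof}

\end{document}
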